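\documentclass{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\oX}{\overline X}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}
\def\bs{\backslash}
\def\wt{\widetilde}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\e{\epsilon}
\def\l{\lambda}
\def\o{\omega}
\numberwithin{equation}{section}

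\begin{document}
\title[Algebraic approximation near the Tsen--Lang bound]
{Algebraic approximation of holomorphic maps \\ near the Tsen--Lang bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Holomorphic maps, algebraic maps, Runge approximation,
complete intersections, Tsen--Lang theorem}

\begin{abstract}
We prove an algebraic approximation theorem for holomorphic maps from
affine manifolds of dimension $m$ to general complete intersections of
multidegree $(d_1,\ldots,d_c)$ in $\P_n$, in the range
$n\ge (1+o(1))\sum d_i^m$. No algebraic spray on the target is needed.
The theorem extends to sections of families, where the leading
constant $1$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following property of a complex algebraic
manifold $Y$. By an algebraic map we always mean a morphism.

\smallskip
\textbf{Algebraic approximation in dimension $m$}:
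{\em If $X$ is an affine algebraic manifold of dimension at most $m$,
then every holomorphic map $X\to Y$ homotopic to an algebraic map is a
limit of algebraic maps, uniformly on compacts in $X$.}
\smallskip

Forstneri\v c proved that an algebraically subelliptic manifold has this
property for every $m$ (theorem 1.1 in \cite{F}). His proof substitutes
polynomials into algebraic sprays, and the method was developed further
in \cite{BK} and \cite{KM}. Algebraic subellipticity is equivalent to
algebraic ellipticity \cite{KZ}, and to the approximation of homotopies
in all dimensions \cite{LT}. It holds for rational projective manifolds
\cite{Ba} and for some irrational ones, see for instance \cite{DKZ}.
However, it implies unirationality. For hypersurfaces of large degree $d$
in $\P_n$, the published unirationality bounds known to us are at least
doubly exponential in $d$; the bound in \cite{BR} is $n\ge 2^{d!}$.

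For $m=1$ sprays are unnecessary. After work of Benoist and Wittenberg
\cite{BW}, Du, Guo and Xie \cite{DGX} proved algebraic approximation for
maps from affine curves to all rationally connected projective manifolds.
For a smooth complete intersection of multidegree $(d_1,\ldots,d_c)$
in $\P_n$ this is the range $\sum d_i\le n$. Its analogue in dimension
$m$ is the {\em Tsen--Lang range}
$$
   D:=d_1^m+\cdots+d_c^m\le n,
$$
in which equations of these degrees are solvable over the function field
of any $m$-dimensional variety (see \cite{La}). We reach this range up to
a term of lower order.

\begin{theorem}
\label{t1.1}
Let $m,c\ge 1$ and $d_1,\ldots,d_c\ge 2$, and assume that
\begin{equation}
\label{bound}
    n\ \ge\ D+3\cdot 11^m\, D^{m/(m+1)}.
\end{equation}
Then a general complete intersection $Y\subset\P_n$ of multidegree
$(d_1,\ldots,d_c)$ has the following property. Let $X$ be an affine
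algebraic manifold of dimension at most $m$ and $K\subset X$ a compact
$\cH(X)$-convex set. A holomorphic map $f\colon K\to Y$ is a uniform
limit of algebraic maps $X\to Y$ if and only if
\begin{itemize}
\item[(P)] $f^*\cO(1)$ is topologically isomorphic on $K$ to the
restriction of an algebraic line bundle on $X$.
\end{itemize}
\end{theorem}

Here {\em general} refers to a dense Zariski open set of equations, which
does not depend on $X$. Condition (P) holds if $f$ is homotopic to an
algebraic map, so we obtain the conclusions of theorem 1.1 and
corollary 1.2 in \cite{F} for these targets.

\begin{corollary}
\label{c1.2}
The manifolds $Y$ of theorem \ref{t1.1} have algebraic approximation in
dimension $m$. Holomorphic maps to $Y$ from compact convex sets in $\C^m$
are uniform limits of algebraic maps $\C^m\to Y$.
\end{corollary}

For maps from surfaces to a hypersurface of degree $d$, the bound
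\eqref{bound} reads $n\ge d^2+O(d^{4/3})$. For intersections of $c$
quadrics it reads $n\ge 2^mc+O_m(c^{m/(m+1)})$.
A more precise bound is given in proposition \ref{p5.3}.

The equations may also vary. Fix globally generated line bundles
$M_1,\ldots,M_c$ on a compact algebraic manifold $B$. A {\em system} on
$B$ is a $c$-tuple $F=(F_1,\ldots,F_c)$, where $F_i$ is a form of degree
$d_i$ in $n+1$ variables with coefficients in $H^0(B,M_i)$. We denote its
zero set by $Z_F\subset B\times\P_n$. In this setting the leading term of
\eqref{bound} cannot be improved.

\begin{theorem}
\label{t1.3}
Let $\oX$ be a projective manifold of dimension $m$, and let
$X\subset\oX$ be the complement of an effective ample divisor.
\begin{itemize}
\item[(a)] Assume \eqref{bound} and let $F$ be a general system on $\oX$.
Every holomorphic section of $Z_F$ over a compact $\cH(X)$-convex set
$K\subset X$ which satisfies {\rm (P)} is a uniform limit of algebraic
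sections $\oX\to Z_F$.
\item[(b)] If $c\le n<D$ then this fails for $X=\C^m\subset\P_m$,
$M_i=\cO(m(d_i-1))$, a very general $F$, and a suitable ball $K$.
\end{itemize}
\end{theorem}

The next result combines our theorem with that of Forstneri\v c, which
corresponds to the case of no equations.

\begin{corollary}
\label{c1.4}
Let $B_0$ be an algebraically subelliptic Zariski open subset of a compact
algebraic manifold $B$. If $n-\dim B$ satisfies \eqref{bound} and $F$ is
a general system on $B$, then $Y=Z_F\cap(B_0\times\P_n)$ has algebraic
approximation in dimension $m$.
\end{corollary}

We do not reach the exact range $D\le n$, and we do not treat every smooth
complete intersection. Optimality is proved only for families; see \S 6.

In place of sprays we use unobstructed maps $\P_m\to Y$, which we call
{\em teeth}. In \S 3 we glue a merely {\em continuous} field of teeth into
an algebraic map. In \S 4 we construct such fields from a dimension
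estimate, which is proved in \S 5.

Several ideas are borrowed. Attaching teeth goes back to Koll\'ar, Miyaoka
and Mori \cite{KMM}; analytic versions for curves are in \cite{Go} and
\cite{DGX}. Our condition on teeth is modelled on very free curves and on
the very twisting surfaces of de Jong and Starr \cite{dJS}. The gluing is
organized like Viro's patchworking (see \cite{St}). Lemma \ref{l4.1} uses
Bott's proof of the Lefschetz theorem \cite{Bo}, and lemma \ref{l5.2}
adapts an argument of Nenashev \cite{Ne}. For results on the dimension of
spaces of maps from $\P_m$ to hypersurfaces see \cite{Ms}.

\section{Preliminaries}

We write $\cH(X)$ for the algebra of holomorphic functions on $X$. A map is
holomorphic on a compact set if it is holomorphic in a neighborhood of it.

Put $N=n+1$, and let $\cF$ be the vector space of $c$-tuples of forms of
degrees $d_1,\ldots,d_c$ on $\C^N$. A {\em regular solution} of $F\in\cF$
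is a point $y\in\C^N$ such that $F(y)=0$ and $dF_y$ is surjective. Since
$d_i\ge2$, such a point is nonzero.

Fix an integer $e>m$. Let $P_j$ be the space of forms of degree $j$ in
$w=(w_0,\ldots,w_m)$. For $Q\in P_e^N$ the condition $F(Q)=0$ consists of
$$
    r=\sum_i\dim P_{d_ie}
$$
equations on the coefficients of $Q$.

\begin{definition}
\label{def1}
A {\em tooth} of $F\in\cF$ is an element $Q\in P_e^N$ such that $F(Q)=0$
and the linear map
\begin{equation}
\label{free}
   P_{e-m-1}^N\longrightarrow \bigoplus_i P_{d_ie-m-1},\qquad
   A\mapsto dF_Q(A),
\end{equation}
is surjective. Its {\em base point} is $Q(1,0,\ldots,0)$. Let
$B_F\subset P_e^N$ be the cone of solutions of $F(Q)=0$ which are not
teeth. We call $F$ {\em admissible} if $\codim B_F>r+6m$ in $P_e^N$.
\end{definition}

The {\em support} of a monomial is the set of variables which occur in it.
For $\emptyset\ne I\subset\{0,\ldots,m\}$, let $Q_I$ be the sum of the terms
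of $Q$ with support exactly $I$, and put $Q|_I=\sum_{J\subset I}Q_J$.
Then $F(Q)_I$ depends only on $Q|_I$.

\begin{lemma}
\label{l2.2}
If $Q$ is a tooth, then for every $I$ the derivative of $F(Q)_I$ with
respect to $Q_I$ is surjective. In particular the base point is a regular
solution.
\end{lemma}

\begin{proof}
Multiply \eqref{free} by forms of degree $m+1-|I|$. This shows that
$dF_Q$ maps $P_{e-|I|}^N$ onto $\bigoplus_i P_{d_ie-|I|}$. Now set $w_j=0$
for $j\notin I$ and multiply by $\prod_{j\in I}w_j$.
\end{proof}

From now on the coefficient bundles $M_i$ of a system may be arbitrary.
A system $F$ on $\oX$ has at each point $z$ a value $F_z\in\cF$, defined up
to rescaling its components. For any line bundle $L$ it defines a map
$$
   F\colon V=L^{\oplus N}\longrightarrow W=\bigoplus_i W_i,
   \qquad W_i=M_i\otimes L^{d_i},
$$
which is polynomial on the fibers. We can therefore speak of regular
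solutions in $V_z$, and of teeth with coefficients in $V_z$.

We shall use two standard tools. The first is Newton's method.

\begin{lemma}
\label{l2.3}
Let $C\ge1$ and let $\Phi$ be a polynomial map between finite dimensional
normed spaces, with $d\Phi$ being $C$-Lipschitz on the unit ball around
$u$. Assume that $\|\Phi(u)\|\le 1/(8C^3)$, and that for every $s$ there
is a vector $R(s)$ with
$$
   \|R(s)\|\le C\|s\|,\qquad \|d\Phi_u(R(s))-s\|\le \|s\|/4.
$$
Then $\Phi$ has a zero $u'$ with $\|u'-u\|\le 2C\|\Phi(u)\|$, and
$d\Phi_{u'}$ is surjective. If $R$ is linear and the data depend
continuously or holomorphically on a parameter, then so does $u'$.
\end{lemma}

\begin{proof}
On the ball of radius $2C\|\Phi(u)\|$ around $u$ we have
$\|d\Phi-d\Phi_u\|\le 1/(4C)$. Hence each step of the iteration
$u\mapsto u-R(\Phi(u))$ at least halves $\|\Phi\|$, and the iterates stay
in this ball. At the limit $\|d\Phi_{u'}(R(s))-s\|\le\|s\|/2$, which gives
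surjectivity.
\end{proof}

The second is a special case of Michael's selection theorem
(\cite{Mi}, theorem 1.2).

\begin{theorem}
\label{michael}
Let $T$ be a compact subset of a manifold of real dimension $2m$, and let
$O$ be an open subset of a locally trivial bundle over $T$ whose fiber is
a manifold. If all fibers of $O\to T$ are nonempty and
$(2m-1)$-connected, then every continuous section of $O$ over a closed,
possibly empty, subset of $T$ extends to $T$.
\end{theorem}

\section{Algebraic approximation}

Let $\oX$ be a projective manifold of dimension $m$ with a system $F$.
Let $\rho=(x_0:\cdots:x_m)\colon\oX\to\P_m$ be a finite map; it is flat
because $\oX$ is smooth. Put $H=\rho^*\cO(1)$. We use the same notation for
functions or subsets on $\P_m$ and for their pull-backs to $\oX$.
In estimates we normalize $\sum|x_i|=1$, so that
$\mu=(|x_0|,\ldots,|x_m|)$ lies in the standard simplex $\Delta$. Set
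$$
    \Theta_s=\{\mu_0\ge s\}\subset\oX,\qquad 0<s<1.
$$
These sets are compact and holomorphically convex in $\{x_0\ne0\}$.

After replacing $L$ by $L\otimes H^l$ for a large $l$, we may assume that
\begin{equation}
\label{gen}
   \bigoplus_{l\ge0}H^0(\oX,E\otimes H^l)
   \text{ is generated by } H^0(\oX,E) \text{ over }\C[x_0,\ldots,x_m]
\end{equation}
for $E=V,W_1,\ldots,W_c$. This replacement changes nothing over
$\{x_0\ne0\}$, where $x_0$ trivializes $H$.

\begin{theorem}
\label{t3.1}
Assume \eqref{gen}. Let $Q(z)$, $z\in\oX$, be a continuous field of teeth
with coefficients in $V$, whose base point $f$ is holomorphic on
$\Theta_{1/3}$. Then $f$ is a uniform limit on $\Theta_{2/3}$ of sections
$u/x_0^l$, where $u\in H^0(\oX,V\otimes H^l)$ is a regular solution at
every point of $\oX$.
\end{theorem}

We first divide $\P_m$ into one large cell and many thin ones.
Let $o=(1,0,\ldots,0)\in\Delta$. Given a finite set
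$A\subset\Delta\cap\Q^{m+1}$ and constants $c_a>0$, put
$$
  \phi_a=c_a\prod_i\mu_i^{a_i},\qquad \phi=\max_{a\in A}\phi_a,\qquad
  C_S=\{\phi_a=\phi \text{ for all } a\in S\}\quad (S\subset A).
$$
A nonempty set $S$ is called a {\em simplex} if $C_S\ne\emptyset$.

\begin{lemma}
\label{l3.2}
For every $\eta>0$ one can choose $A\ni o$ and $c_a$, with $c_o=1$ and
$\phi>0$, so that:
\begin{itemize}
\item[(i)] the convex hulls of the simplices cover $\Delta$;
\item[(ii)] there is a coloring $\kappa\colon A\to\{0,\ldots,m\}$, with
$\kappa(o)=0$, which is injective on every simplex;
\item[(iii)] $\mu(C_{\{a\}})$ has diameter less than $\eta$ for $a\ne o$;
\item[(iv)] $C_{\{o\}}\subset\Theta_{1/3}$, and $\phi_o>\phi_a$ on
$\Theta_{2/3}$ for $a\ne o$.
\end{itemize}
\end{lemma}

\begin{proof}
For $t\in\Delta$ let $G(t,\mu)=\prod_{t_i>0}(\mu_i/t_i)^{t_i}$. Then
$G(t,t)=1$, and Pinsker's inequality gives
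$G(t,\mu)\le\exp(-|t-\mu|^2/2)$. Let $\e>0$ be small. By compactness there
is a finite set $A_0$ of rational points, containing the vertices of
$\Delta$, such that $\max_{t\in A_0}G(t,\cdot)>1-\e$ on $\Delta$. Put
$\phi_o=\mu_0$ and $\phi_t=G(t,\mu)/2$ for the other $t\in A_0$. Then
$\psi:=\max_{A_0}\phi_t\ge(1-\e)/2$.

The lower convex hull of the points $(t,-\log c_t)$ defines a polyhedral
subdivision of $\Delta$. Discard the points of $A_0$ which are not vertices
of it; this does not change $\psi$. Identify each face $\sigma$ with its
set of vertices. If $\dim\sigma>0$, add its barycenter $b_\sigma$ with
$$
    \phi_{b_\sigma}=(1+\e_\sigma)\prod_{t\in\sigma}\phi_t^{1/|\sigma|}.
$$
For sufficiently small $\e_\sigma>0$ this performs the stellar subdivision
at $b_\sigma$ (see \cite{DRS}). Treating the faces in order of decreasing
dimension, we obtain the barycentric subdivision. Let $A$ be its set of
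vertices, and color $b_\sigma$ by $\dim\sigma$; the old vertices get
color $0$.

At a point where all $\mu_i>0$, the indices $a$ with $\phi_a=\phi$ form a
face of this triangulation, and every face occurs. Replacing zero
coordinates of $\mu$ by very small positive ones does not change this set
of indices. So our simplices are exactly the faces, and (i) and (ii) hold.

Let $\sigma\ne\{o\}$ be a face of the first subdivision, and let
$\e_\sigma$ be small. On $C_{\{b_\sigma\}}$ we have
$\phi_t\ge(1-\e)\psi$ for every $t\in\sigma$. Taking $t\ne o$ gives
$G(t,\mu)\ge(1-\e)^2$, which proves (iii). On $C_{\{o\}}$ we have
$\mu_0\ge\psi\ge1/3$. On $\Theta_{2/3}$ we have
$\phi_t\le\frac34\phi_o$ for $t\in A_0\bs\{o\}$, and hence
$\phi_{b_\sigma}<\phi_o$. This proves (iv).
\end{proof}

Let $U_S$ be the affine open set where $x_i\ne0$ for every $i$ such that
$a_i>0$ for some $a\in S$. Then $C_S$ is a compact subset of $U_S$,
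defined there by inequalities $|h|\le1$ with regular functions $h$.
So Cartan's theorem B applies near $C_S$. By the Oka--Weil theorem, a
section which is holomorphic on $C_S$ is a uniform limit, in a
neighborhood of $C_S$, of regular sections over $U_S$.

Introduce a variable $\o_a$ for each $a\in A$. A {\em formal section} is a
finite sum $\sum_\a s_\a\o^\a$, where $\a\in\N^A$ and $s_\a$ is a germ of a
holomorphic section along $C_{\supp\a}$. Thus $s_\a=0$ unless $\supp\a$ is
a simplex. Formal sections are multiplied by restricting the coefficients,
using $C_{S\cup S'}=C_S\cap C_{S'}$.

\begin{lemma}
\label{l3.3}
If $\eta$ is small enough, there is a formal section
$q=\sum_{|\a|=e}q_\a\o^\a$ of $V$ such that $F(q)=0$, the coefficient of
$\o_o^e$ is $f$, and the following holds. For every $i$, every $\g$ with
$|\g|=d_ie$, and every germ $g$ of a section of $W_i$ along
$C_{\supp\g}$, there is a formal section $b=\sum_{|\a|=e}b_\a\o^\a$ of $V$
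such that
\begin{equation}
\label{linear}
   dF_q(b)=g\,\o^\g,\qquad \supp\a\supset\supp\g \ \text{ whenever }
   b_\a\ne0.
\end{equation}
\end{lemma}

\begin{proof}
We first note that on a fiber of $\mu\colon\oX\to\Delta$, every continuous
section of an algebraic vector bundle is a uniform limit of sections which
are holomorphic near that fiber. Indeed, the fiber is the preimage of a
real torus $T$ lying in an affine chart $U\subset\P_m$ on which Laurent
monomials are dense in $C(T)$, by the Stone--Weierstrass theorem. So the
closure of the regular sections over $\rho^{-1}(U)$ is a $C(T)$-module.
It takes arbitrary values on each finite fiber of $\rho$, and a partition
of unity on $T$ proves the claim.

By lemma \ref{l2.2}, the derivative of $F(Q)_I$ with respect to $Q_I$ has a
continuous right inverse $R_I$. We measure forms by their largest
coefficient. Compactness of $\oX$ and lemma \ref{l2.3} give $\delta_0>0$
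and $C\ge1$ with the following property. Suppose that on some open set
$\wt Q$ is a holomorphic field of forms in the variables $w_j$ $(j\in I)$
within $\delta\le\delta_0$ of $Q|_I$, and that $R_I$ is within $\delta_0$
of a holomorphic bundle map. Then $\wt Q_I$ can be changed holomorphically
so that $F(\wt Q)_I=0$. The new field is within $C\delta$ of $Q|_I$, and
the derivative of $F(\wt Q)_I$ with respect to $\wt Q_I$ is surjective.

Put $\delta=\delta_0C^{-m-1}$. Every point of $\Delta$ has a neighborhood
over which $Q$ and all $R_I$ are within $\delta$ of holomorphic objects.
Let $\eta$ be a Lebesgue number of this covering.

We construct the terms of $q$ with support $\tau$ by induction on the
simplex $\tau$, within $C^{|\tau|}\delta$ of $Q_{\kappa(\tau)}$. Here
$\o_a$ is identified with $w_{\kappa(a)}$ for $a\in\tau$. For
$\tau=\{o\}$ take $f\o_o^e$, which is possible by (iv). For any other
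$\tau$, (iii) provides holomorphic approximations of $Q_{\kappa(\tau)}$ and
$R_{\kappa(\tau)}$ near $C_\tau$. The terms belonging to the proper faces
of $\tau$ are already defined near $C_\tau$. The preceding paragraph
corrects the approximation of $Q_{\kappa(\tau)}$ so that the terms of
$F(q)$ with support $\tau$ vanish. This gives $F(q)=0$.

We prove \eqref{linear} by descending induction on $\tau=\supp\g$.
By the surjectivity just obtained and theorem B, there is a formal section
$b$, all of whose terms have support $\tau$, such that every term of
$dF_q(b)-g\o^\g$ has support strictly containing $\tau$. These terms are
removed by the induction hypothesis.
\end{proof}

Next we introduce norms. For a monomial $x^\l$ put
$$
    \|x^\l\|=\max_{\P_m}\,|x^\l|/\phi^{|\l|},
$$
and let the norm of a homogeneous polynomial be the sum of the norms of its
terms. This norm is submultiplicative. For each bundle $E$ in \eqref{gen}
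fix a basis $g_1,\ldots,g_J$ of $H^0(E)$, and for $s\in H^0(E\otimes H^l)$
put
$$
    \|s\|=\min\Big\{\sum_j\|p_j\|\colon s=\sum_j p_jg_j\Big\}.
$$
Two bounds hold with constants independent of $l$. First,
$|s|\le C\|s\|\phi^l$ pointwise. Second, the symmetric multilinear map
associated to $F_i$, acting on $H^0(V\otimes H^l)$, has norm at most $C$.
The latter holds because its value on any $d_i$ basis elements of $H^0(V)$
is a fixed element of $H^0(W_i)$.

The $g_j$ generate the vector bundle $\rho_*E$. Choose an algebraic
splitting of $\cO^J\to\rho_*E$ over $U_S$. It writes a regular section $s$
of $E$ over $U_S$ as $s=\sum_{j,\nu}p_{j\nu}x^\nu g_j$, with Laurent
monomials $x^\nu$ of degree zero which are regular on $U_S$. Set
$$
    \|s\|_S=\sum_{j,\nu}|p_{j\nu}|\max_{C_S}|x^\nu|,
$$
which is $0$ if $C_S=\emptyset$. If $\Omega$ is a neighborhood of $C_S$,
then
\begin{equation}
\label{cauchy}
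    \|s\|_S\le C_\Omega\sup_\Omega|s|.
\end{equation}
Indeed, the splitting is continuous on holomorphic sections, so it
suffices to treat a Laurent polynomial $p$ on $\P_m$. For some $\delta>0$,
multiplying the coordinates of a point of $C_S$ by factors of modulus
between $\exp(-\delta)$ and $\exp\delta$ keeps the point in $\Omega$.
The Cauchy inequalities give
$|p_\nu|\max_{C_S}|x^\nu|\le\exp(-\delta\sum|\nu_i|)\sup_\Omega|p|$,
and we sum over $\nu$.

\begin{lemma}
\label{l3.4}
Fix a regular section $s$ of $E$ over $U_S$ and a number $\theta>0$.
Let $\xi$ be a constant multiple of a monomial of degree $l$ such that
$$
    |\xi|\le\phi^{\,l}\prod_{a\in S}(\phi_a/\phi)^{\theta k}.
$$
If $k$ is large then $\xi s\in H^0(E\otimes H^l)$, and
$\|\xi s\|\le\|s\|_S+o(1)$ as $k\to\infty$, uniformly in $\xi$ and $l$.
\end{lemma}

\begin{proof}
Let $x^\nu$ be one of the finitely many monomials occurring in $s$.
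For large $k$ the function
$|x^\nu|\prod_{a\in S}(\phi_a/\phi)^{\theta k}$ is continuous on $\P_m$.
As $k\to\infty$ it decreases to $|x^\nu|$ on $C_S$ and to $0$ elsewhere.
By compactness its maximum tends to $\max_{C_S}|x^\nu|$. This function
dominates $|\xi x^\nu|/\phi^l$. Hence $\xi x^\nu$ has no negative
exponents, and the estimate follows by summing over the terms of $s$.
\end{proof}

\noindent\textit{Proof of theorem \ref{t3.1}.}
Take $q$ from lemma \ref{l3.3}, together with the finitely many solutions
$b$ of \eqref{linear} in which $g$ is a basis element of some $H^0(W_i)$.
Approximate all their coefficients by regular sections over the sets
$U_{\supp\a}$. This gives sequences $q^j$ and $b^j$ whose coefficients
converge to those of $q$ and $b$ in fixed neighborhoods of the cells.

Let $k$ be divisible by the denominators of all points of $A$, and
substitute
$$
    \o_a=c_a^k\,x^{ka},\qquad\text{so that}\quad |\o_a|=\phi_a^k.
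$$
Below, $C$ is independent of $j$ and $k$, the numbers $\e_j>0$ tend to
zero, and every estimate holds for all $k$ sufficiently large depending
on $j$.

Let $u$ be the result of the substitution in $q^j$. Before the
substitution, the coefficient of $\o^\b$ in $F(q^j)$ is regular on
$U_{\supp\b}$. If $\supp\b$ is a simplex, this coefficient tends to zero
near $C_{\supp\b}$ as $j\to\infty$; otherwise its seminorm is zero. By
\eqref{cauchy} and lemma \ref{l3.4},
\begin{equation}
\label{approx}
   u\in H^0(V\otimes H^{ek}),\qquad \|u\|\le C,\qquad \|F(u)\|\le\e_j.
\end{equation}

We now invert $dF_u$ approximately. Let $\xi=x^\l/\|x^\l\|$ with
$|\l|=d_iek$, and let $g$ be a basis element of $H^0(W_i)$. By (i) there
is a simplex $\tau$ such that $\l=k\sum_{a\in\tau}t_aa$, where $t_a\ge0$
and $\sum t_a=d_ie$. Then
$$
    |\xi|=\prod_{a\in\tau}\phi_a^{kt_a}.
$$
Indeed, the two sides are proportional, and after division by
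$\phi^{|\l|}$ both have maximum $1$, because $C_\tau\ne\emptyset$.

Round the $t_a$ to integers $\g_a\ge0$ with the same sum, rounding up those
with the largest fractional parts. Since $|\tau|\le m+1$, every fractional
part which is rounded up is at least $1/(m+1)$. Thus
$t_a-\g_a\ge-m/(m+1)$. Put $\zeta=\xi/\o^\g$, and let $t_a=\g_a=0$ for
$a\notin\tau$. If $\supp\b\supset\supp\g$, then
$$
    |\zeta\o^\b|=\prod_{a\in A}\phi_a^{k(t_a-\g_a+\b_a)}.
$$
Here all the numbers $t_a-\g_a+\b_a$ are nonnegative, and they are at least
$1/(m+1)$ for $a\in\supp\b$. So lemma \ref{l3.4} applies to $\zeta\o^\b$
with $S=\supp\b$ and $\theta=1/(m+1)$.

Let $b$ solve \eqref{linear} for this $g$ and $\g$. Every monomial of
$b^j$ and of $dF_{q^j}(b^j)-g\o^\g$ has support containing $\supp\g$.
The coefficients of the latter expression tend to zero near their cells.
Therefore $\zeta b^j\in H^0(V\otimes H^{ek})$, and
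$$
   \|\zeta b^j\|\le C,\qquad \|dF_u(\zeta b^j)-\xi g\|\le\e_j,
$$
uniformly in $\xi$. By the definition of the norm, every
$s\in\bigoplus_iH^0(W_i\otimes H^{d_iek})$ is a linear combination of
elements $\xi g$ whose coefficients have absolute sum $\|s\|$. Taking the
same combination of the $\zeta b^j$, we get $R(s)$ with
$\|R(s)\|\le C\|s\|$ and $\|dF_u(R(s))-s\|\le\e_j\|s\|$.

For large $j$, this and \eqref{approx} allow us to apply lemma \ref{l2.3}.
We obtain $u'\in H^0(V\otimes H^{ek})$ with $F(u')=0$ and
$\|u'-u\|\le C\e_j$, such that $dF_{u'}$ is surjective on global sections.
The bundles $W_i\otimes H^{d_iek}$ are globally generated, so $u'$ is a
regular solution at every point.

On $\Theta_{2/3}$ we have $\phi=|x_0|$ and $\o_o=x_0^k$, so
$|u'-u|/|x_0|^{ek}\le C\e_j$ there. By (iv), $\Theta_{2/3}$ misses
$C_{\supp\a}$ unless $\o^\a=\o_o^e$. As in the proof of lemma \ref{l3.4},
all the other terms of $u/x_0^{ek}$ tend to zero uniformly on
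$\Theta_{2/3}$ as $k\to\infty$. The remaining term is the coefficient of
$\o_o^e$ in $q^j$, which tends to $f$ as $j\to\infty$. \qed

\section{Continuous fields of teeth}

We keep the notation of \S 3. On a graded vector bundle
$E=\bigoplus_{j\ge1}E_j$ we let $\C^*$ act with weight $j$ on $E_j$.

\begin{lemma}
\label{l4.1}
Let $E$ and $E'$ be graded continuous complex vector bundles on $\oX$, with
$E'$ of rank $p$. Let $G\colon E\to E'$ be a continuous equivariant map
which is polynomial on the fibers. Let $S\subset G^{-1}(0)$ be a closed
invariant set containing the zero section. Assume that each $S_z$ is
algebraic of codimension greater than $p+3m$ in $E_z$, and that $G_z$ is
a submersion at the points of $G_z^{-1}(0)\bs S_z$. Then every continuous
section $y$ of $G^{-1}(0)\bs S$ over a closed set $T\subset\oX$ extends
to $\oX$.
\end{lemma}

\begin{proof}
Put $s=p+2m+1$ and $t_0=(1,0,\ldots,0)\in\C^s$. The equivariant polynomial
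maps $\iota\colon\C^s\to E_z$ form a vector bundle on $\oX$. Call $\iota$
{\em good} if $\iota(t)\notin S$ for all $t\ne0$. This is an open condition.

For $t\ne0$ the evaluation $\iota\mapsto\iota(t)$ is surjective. So in each
fiber the maps which are not good form an algebraic set of codimension at
least $(p+3m+1)-(s-1)=m+1$. For $z\in T$ the same holds in the affine space
$\{\iota(t_0)=y(z)\}$, on which the evaluation is still surjective for
$t\notin\C t_0$. In both cases the good maps form a $2m$-connected set.
Apply theorem \ref{michael} first over $T$ and then over $\oX$. We get a
continuous family of good maps $\iota_z$ with $\iota_z(t_0)=y(z)$ on $T$.

Let $\Psi_j$ be the component of $\Psi=G\circ\iota_z$ in $E'_j$; it is
homogeneous of degree $j$. Choose Hermitian metrics and a common multiple
$J$ of the weights, and put $h_z=\sum_j|\Psi_j|^{2J/j}$. We claim that for
every $\e>0$ the set
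$$
    O_z=\{t\in\C^s\colon |t|=1,\ h_z(t)<\e\}
$$
is nonempty and $(2m-1)$-connected. It is nonempty because $s>p$.

Consider the function $\log h_z-J\log|t|^2$ on $\{h_z>0\}\subset\P_{s-1}$.
The Levi form of $\log h_z$ vanishes on $\ker d\Psi_t$. By Euler's formula
this kernel does not contain $t$. So the Levi form of our function is
negative definite on a subspace of dimension at least $s-p=2m+1$. Hence
the critical points of any $C^2$-close Morse function have index at least
$2m+1$. It follows that $\P_{s-1}$ is $2m$-connected relative to every
regular sublevel set, and by exhaustion relative to the image of $O_z$.
Pulling back by the Hopf fibration, the pair $(S^{2s-1},O_z)$ is
$2m$-connected. As $S^{2s-1}$ is $2m$-connected, the claim follows.

Theorem \ref{michael} now gives a continuous map $t(z)\in O_z$ with
$t(z)=t_0$ on $T$. The section $\iota_z(t(z))$ lies in a compact set which
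is disjoint from $S$ and independent of $\e$. For small $\e$ it is thus
close to the part of $G^{-1}(0)$ in that compact set, where $G$ is a
submersion on the fibers. Lemma \ref{l2.3} corrects it to a continuous
section of $G^{-1}(0)\bs S$, without changing it on $T$.
\end{proof}

\begin{proposition}
\label{p4.2}
Assume that $F_z$ is admissible for every $z\in\oX$. Then the solutions of
$F_z$ which are not regular have codimension greater than $c+3m$ in $V_z$.
Every holomorphic regular solution $f$ on $\Theta_{1/4}$ is a uniform limit
there of base points of continuous fields of teeth on $\oX$, these base
points being holomorphic in the interior of $\Theta_{1/4}$.
\end{proposition}

\begin{proof}
Let $y\in V_z$ be a solution. Write a form with base point $y$ as
$Q=yw_0^e+Q'$, where $Q'$ has no term $w_0^e$. Then $F(Q)=0$ consists of
$r-c$ equations on $Q'$. They are equivariant for the action which
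multiplies $w_1,\ldots,w_m$ by a common scalar, and all weights are
positive. Let $B_y$ be the invariant set of those $Q'$ for which
$Q\in B_{F_z}$. It contains $0$, since for $Q=yw_0^e$ the $i$-th component
of \eqref{free} is divisible by $w_0^{(d_i-1)e}$. By lemma \ref{l2.2}, the
$r-c$ equations define a submersion at every solution outside $B_y$.

Let $S\subset V$ be the set of solutions $y$ with
$\codim B_y\le r-c+3m$. The dimension of $B_y$ equals its local dimension
at $0$, so $S$ is a closed algebraic set; it is invariant under scaling.
It contains every solution which is not regular, because such a point is
not the base point of any tooth. Finally,
$$
   r+6m<\codim B_{F_z}\le\codim S_z+(r-c+3m),
$$
so $\codim S_z>c+3m$. This proves the first assertion.

Next we move $f$ off $S$. Near $\Theta_{1/4}$ choose holomorphic sections
$v_1,\ldots,v_p$ generating $V$ and a holomorphic right inverse of $dF_f$.
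Lemma \ref{l2.3} corrects $f+\sum t_jv_j$, for small $t\in\C^p$, to a
holomorphic family of regular solutions $f_t$ with $f_0=f$. For each $z$
the map $t\mapsto f_t(z)$ is a submersion to the manifold of regular
solutions in $V_z$. Hence the analytic set $\{(z,t)\colon f_t(z)\in S\}$
has dimension less than $p$. So $f_t$ avoids $S$ for almost every small $t$.

Lemma \ref{l4.1}, applied to $F\colon V\to W$, extends such an $f_t$ from
$\Theta_{1/4}$ to a continuous solution $y$ on $\oX$ which avoids $S$.
Apply the lemma again, with $T=\emptyset$, to the $r-c$ equations on $Q'$
and the sets $B_{y(z)}$. This gives a continuous field of teeth with base
point $y$.
\end{proof}

\section{General complete intersections}

We now show that most $F\in\cF$ are admissible. The Tsen--Lang number
enters through the following lemma. For a subspace $U\subset P_e$, let
$U^d\subset P_{de}$ be the span of the products of $d$ elements of $U$.

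\begin{lemma}
\label{l5.1}
If $U$ has codimension $a$ in $P_e$, then $U^d$ has codimension at most
$d^ma$ in $P_{de}$.
\end{lemma}

\begin{proof}
The function $\dim U^d$ on the Grassmannian is lower semicontinuous and
invariant under $GL_{m+1}$. By Borel's fixed point theorem we may therefore
assume that $U$ is fixed by a Borel subgroup. Then $U$ is spanned by
monomials, and we may take it to be stable under the operators
$w_j\,\partial/\partial w_0$. Set $w_0=1$. The exponents of $U$ form a
subset $E$ of $\{\a\in\N^m\colon|\a|\le e\}$ which is closed under
increasing coordinates within this simplex.

Let $\b\in\N^m$ with $|\b|\le de$, and put $\a=\lfloor\b/d\rfloor$
coordinatewise. Distributing the remainder $\b-d\a$, we can write
$\b=\a_1+\cdots+\a_d$ with $\a_j\ge\a$ and $|\a_j|\le e$. So $w^\b\in U^d$
if $\a\in E$. Each of the $a$ exponents outside $E$ arises from at most
$d^m$ exponents $\b$.
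\end{proof}

Put
$$
  v=\dim P_e=\binom{e+m}{m},\qquad v'=\dim P_{e-m-1}=\binom{e-1}{m},
$$
$$
  \cG=\bigoplus_iP_{(d_i-1)e},\qquad \cT=\bigoplus_iP_{d_ie-m-1},\qquad
  r'=\dim\cT.
$$
Note that
\begin{equation}
\label{ratio}
   D\ \le\ \frac{r'}{v'}=\sum_i\prod_{j=1}^m\frac{d_ie-j}{e-j}
   \ \le\ D\Big(\frac{e}{e-m}\Big)^m.
\end{equation}
For $G_1,\ldots,G_j\in\cG$ let
$T(G_1,\ldots,G_j)=\sum_lP_{e-m-1}G_l\subset\cT$. We say that the tuple
{\em generates} if this subspace is all of $\cT$.

\begin{lemma}
\label{l5.2}
There is a generating tuple of some length $N_0\le r'/v'+v'-1$. For
$N'\ge N_0$, the tuples in $\cG^{N'}$ which do not generate have
codimension at least $N'-N_0+1$.
\end{lemma}

\begin{proof}
The first part follows the method of \cite{Ne}. Let $t_j$ be the dimension
of $T(G_1,\ldots,G_j)$ for a general tuple. Put
$$
  K(G_1,\ldots,G_j;G)=\{a\in P_{e-m-1}\colon aG\in T(G_1,\ldots,G_j)\}.
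$$
For general arguments this space has dimension $k_j=v'-(t_{j+1}-t_j)$.
Clearly $k_j\le k_{j+1}$.

Suppose that $k_j=k_{j+1}>0$. For general arguments,
$K(G_1,\ldots,G_{j+1};G)$ then equals $K(G_1,\ldots,G_j;G)$. It is thus
independent of $G_{j+1}$, and by symmetry it depends only on $G$. Take a
general $G$ and a nonzero $a$ in this space. Then $aG$ belongs to the
subspace $\cT'$ of those elements of $\cT$ which lie in
$T(G_1,\ldots,G_j)$ for general $G_1,\ldots,G_j$. This subspace is
invariant under $GL_{m+1}$ and under rescaling the summands of $\cT$
separately. The summands are irreducible, so $\cT'$ is a sum of some of
them. All components of $aG$ are nonzero. Hence $\cT'=\cT$ and $t_j=r'$.

Let $j_0$ be the first index with $k_{j_0}>0$. Then $j_0v'=t_{j_0}\le r'$.
From $j_0$ on, $k_{j+1}>k_j$ as long as $t_j<r'$. Since $k_j\le v'$, we
must have $t_j=r'$ for $j=j_0+v'-1$. This proves the first assertion.

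For the second, regard a generating $N_0$-tuple as the coefficients of a
polynomial $G(s)$ in one variable. If $p(s)\ne0$ is a scalar polynomial of
degree at most $N'-N_0$, the $N'$ coefficients of $p(s)G(s)$ span the same
subspace of $\cG$ as those of $G(s)$. So the closed cone of nongenerating
tuples meets a linear space of dimension $N'-N_0+1$ only at the origin.
\end{proof}

\begin{proposition}
\label{p5.3}
Let $e>m$ and $t\ge0$ be integers, and assume that
\begin{equation}
\label{precise}
   n\ \ge\ \sum_{i=1}^c\frac{\binom{d_ie-1}{m}}{\binom{e-1}{m}}
      +2\binom{e+m}{m}+6m+t.
\end{equation}
Then the inadmissible $F$ form a closed algebraic subset of $\cF$ of
codimension greater than $t$. If \eqref{bound} holds, then \eqref{precise}
holds with $t=m$ for a suitable $e$.
\end{proposition}

\begin{proof}
The set is closed because the $B_F$ are cones. It suffices to show that
$$
   \cB=\{(F,Q)\in\cF\times P_e^N\colon Q\in B_F\}
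$$
has codimension greater than $r+6m+t$. We stratify by the span
$U\subset P_e$ of the components of $Q$.

The $Q$ for which $U$ has codimension $a\ge1$ form a set of codimension
$a(N-v+a)$. For such a $Q$, the equation $F(Q)=0$ imposes
$\sum_i\dim U^{d_i}\ge r-aD$ independent linear conditions on $F$, by lemma
\ref{l5.1}. So this part of $\cB$ has codimension at least $r+a(N-v-D)$.
By \eqref{ratio} and \eqref{precise}, this exceeds $r+6m+t$.

Now let $U=P_e$. Choose coordinates $y$ on $\C^N$ in which the first $v$
components of $Q$ form a basis of $P_e$ and the others vanish. For
$\nu>v$ put $G_\nu=(\partial F/\partial y_\nu)(Q)\in\cG$. Then $F(Q)$ is
determined by the terms of $F$ involving only $y_1,\ldots,y_v$, and
$G_\nu$ by the terms which are $y_\nu$ times a monomial in these variables.
As $P_e^d=P_{de}$ for every $d$, the linear map
$$
   \cF\longrightarrow\Big(\bigoplus_iP_{d_ie}\Big)\times\cG^{N-v},\qquad
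   F\mapsto\big(F(Q),G_{v+1},\ldots,G_N\big),
$$
is surjective. If the $G_\nu$ generate, then \eqref{free} is surjective.
By lemma \ref{l5.2}, the $F$ with $Q\in B_F$ therefore have codimension at
least $r+N-v-N_0+1$. By \eqref{precise} this also exceeds $r+6m+t$.

For the last assertion put $\delta=D^{1/(m+1)}\ge1$ and
$e=m+\lceil m\delta\rceil$. By \eqref{ratio},
$$
   r'/v'\le D(1+1/\delta)^m\le D+2^m\delta^m.
$$
Since $(e+m)/m\le4\delta$, we have
$v\le(4\exp(1)\,\delta)^m\le11^m\delta^m$. It remains to note that
$2^m+7m\le11^m$.
\end{proof}

\section{Proofs of the main results}

The positive results of \S 1 follow from the next theorem, in which the
system need not be general.

\begin{theorem}
\label{t6.1}
Let $\oX$ be a projective manifold of dimension $m$, and let $X$ be the
complement of an effective ample divisor. Let $F$ be a system on $\oX$
such that every $F_z$ is admissible. Let $K\subset X$ be compact and
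$\cH(X)$-convex, and let $f\colon K\to\P_n$ be a holomorphic map
satisfying {\rm (P)} such that each $f(z)$ is a regular solution of $F_z$.
Then $f$ is a uniform limit of algebraic maps $\oX\to\P_n$ whose values
are regular solutions.
\end{theorem}

\begin{proof}
Extend the algebraic line bundle in (P) to a line bundle $L$ on $\oX$.
On a small Stein Runge neighborhood $\Omega$ of $K$, the bundles $L$ and
$f^*\cO(1)$ are topologically, hence holomorphically, isomorphic. So $f$ is
given by a holomorphic regular solution in $V=L^{\oplus N}$ over $\Omega$.

Bishop's theorem on special analytic polyhedra (\cite{Bi};
\cite{GR}, chapter VII) gives $g_1,\ldots,g_m\in\cH(\Omega)$ and an open
set $P$, with $K\subset P\Subset\Omega$, which is a union of components of
$\{\max|g_i|<1\}$. Multiply the $g_i$ by a constant slightly larger than
$1$, raise them to a high power, and approximate them by regular functions
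on $X$. We obtain
\begin{equation}
\label{shell}
   \sum|g_i|<1/2\ \text{ on } K,\qquad
   \sum|g_i|>3\ \text{ on } \partial P.
\end{equation}
Write $g_i=x_i/x_0$, where the $x_i$ are sections of a very ample line
bundle and $\{x_0=0\}=\oX\bs X$. This divisor has dimension $m-1$. So after
a small general perturbation of $x_1,\ldots,x_m$, which preserves
\eqref{shell}, the sections have no common zero. Then
$\rho=(x_0:\cdots:x_m)$ is finite, $K\subset\Theta_{2/3}$, and
$\Theta_{1/4}\cap\partial P=\emptyset$.

Proposition \ref{p4.2} and theorem \ref{t3.1} together give the following
statement. Every holomorphic regular solution on $\Theta_{1/4}$ is a
uniform limit on $\Theta_{2/3}$ of sections $u/x_0^l$, where $u$ is an
algebraic regular solution on all of $\oX$.

Apply this first to the finite map $(x_0:\Lambda x_1:\cdots:\Lambda x_m)$
with $\Lambda$ large. Its set $\Theta_{1/4}$ is a small neighborhood of a
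finite set. Each $F_z$ has regular solutions, by the first assertion of
proposition \ref{p4.2}, so there is a holomorphic regular solution on this
neighborhood. We obtain a regular solution $u_0$ in $V$ over all of $X$.

Now apply the statement to $\rho$ and to the solution which equals $f$ near
$\Theta_{1/4}\cap P$ and $u_0$ near $\Theta_{1/4}\bs P$. The resulting
sections $u$ have no zeros, and the maps $[u]\colon\oX\to\P_n$ converge to
$f$ on $K$.
\end{proof}

By Hironaka's theorem, an affine manifold $X$ has a smooth projective
compactification whose boundary is the support of an ample divisor. Indeed,
resolve a projective closure of $X$ by blowing up centers at infinity. Such
a blow-up preserves the condition on the boundary, as one sees by
subtracting the exceptional divisor from a large multiple of the pulled
back ample divisor. Further blow-ups at infinity extend any given algebraic
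map from $X$ to a compact algebraic manifold.

\smallskip
\noindent\textit{Proof of theorem \ref{t1.1}.}
Condition (P) is necessary, because sufficiently close maps $K\to Y$ are
homotopic. For the converse, replace $X$ by $X\times\C^{m-\dim X}$ and $K$
by $K\times\{0\}$, so that $\dim X=m$. By proposition \ref{p5.3}, a general
$F\in\cF$ is admissible, and it defines a smooth complete intersection $Y$.
Apply theorem \ref{t6.1} to the constant system $F$ on a compactification
as above. \qed

\smallskip
\noindent\textit{Proof of theorem \ref{t1.3}.}
(a) The $M_i$ are globally generated, so $F\mapsto F_z$ is surjective for
each $z$. The inadmissible set has codimension greater than $m$. Hence for
a general system $F$, every $F_z$ is admissible. By Bertini's theorem $Z_F$
is also smooth of codimension $c$. Along a holomorphic section the
projection $Z_F\to\oX$ is a submersion, so the section consists of regular
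solutions. Now apply theorem \ref{t6.1}.

(b) Use affine coordinates $z$ on $\C^m$ and consider the classical forms
$$
   F_i=\sum_{\a\in\{0,\ldots,d_i-1\}^m}z^\a\,y_{i,\a}^{d_i},
   \qquad i=1,\ldots,c,
$$
in $D$ variables altogether. They have no nontrivial common zero over
$\C(z)$, since the lexicographic leading exponents of the nonzero terms of
$F_i$ are distinct modulo $d_i$. The same is true after setting all but
$n+1\le D$ of the variables equal to zero.

For each $l$, the systems on $\P_m$ having a nonzero solution in forms of
degree $l$ make up a closed algebraic set, and the example shows that it is
a proper subset. So for a very general $F$ the family $Z_F$ has no rational
section. Its general fiber is nonempty and smooth, since $n\ge c$. Hence it
has a holomorphic section over a small ball, where (P) is automatic. \qed

\smallskip
\noindent\textit{Proof of corollary \ref{c1.4}.}
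By proposition \ref{p5.3} and Bertini's theorem, every $F_z$ $(z\in B)$ is
admissible and $Y$ is smooth. By proposition \ref{p4.2}, the critical set
of $\pi\colon Y\to B_0$ has codimension greater than $m$. We may assume
that $\dim X=m$. Let $f\colon X\to Y$ be holomorphic and homotopic to an
algebraic map, and let $K\subset X$ be compact and $\cH(X)$-convex.

By the local transversality theorem (theorem 4.8 in \cite{F}), $f$ can be
approximated near $K$ by a holomorphic map $f'$ which avoids the critical
set. Then $\pi f'$ extends from a smaller neighborhood of $K$ to a
continuous map $X\to B_0$ homotopic to $\pi f$. Subelliptic manifolds have
the Oka property, so theorem 1.1 in \cite{F} gives algebraic maps
$g_j\colon X\to B_0$ converging to $\pi f'$ near $K$.

Embed $f'$ in a holomorphic family $f'_t$, with $t$ in a small ball of some
$\C^p$, which is submersive in $t$ (see the discussion after theorem 4.8 in
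\cite{F}). Then $\pi f'_t$ is also submersive in $t$. A holomorphic right
inverse of its derivative and the inverse function theorem give holomorphic
maps $f_j\colon K\to Y$ with $\pi f_j=g_j$ and $f_j\to f'$. For large $j$
they satisfy (P) and consist of regular solutions. Extend $g_j$ to a map
$\oX\to B$ and apply theorem \ref{t6.1} to the system $g_j^*F$. \qed

\smallskip
The error term in \eqref{bound} balances two losses. The ratio $r'/v'$
exceeds $D$ by about $D/e$, while \S 5 costs about $e^m$ extra variables.
The following question remains open.

\begin{problem}
Does theorem \ref{t1.1} hold for every smooth complete intersection with
$d_1^m+\cdots+d_c^m\le n$?
\end{problem}

For a fixed target we do not know whether a bound of this size is
necessary. By \cite{F}, a smooth complete intersection with
$\sum d_i\le n$ which fails algebraic approximation in some dimension would
be a Fano manifold that is not algebraically elliptic, and we know of no
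such manifold.

\begin{thebibliography}{KMM}

\bibitem[Ba]{Ba} J.\ Banecki, Retract rational varieties are uniformly
retract rational. arXiv:2411.17892.

\bibitem[BR]{BR} R.\ Beheshti and E.\ Riedl, Linear subspaces of
hypersurfaces. Duke Math.\ J.\ 170 (2021), 2263--2288.

\bibitem[BW]{BW} O.\ Benoist and O.\ Wittenberg, Tight approximation for
rationally simply connected varieties. arXiv:2503.10564.

\bibitem[Bi]{Bi} E.\ Bishop, Mappings of partially analytic spaces.
Amer.\ J.\ Math.\ 83 (1961), 209--242.

\bibitem[BK]{BK} J.\ Bochnak and W.\ Kucharz, Rational approximation of
holomorphic maps. arXiv:2012.02562.

\bibitem[Bo]{Bo} R.\ Bott, On a theorem of Lefschetz. Michigan Math.\ J.\ 6
(1959), 211--216.

\bibitem[dJS]{dJS} A.\ J.\ de Jong and J.\ Starr, Low degree complete
intersections are rationally simply connected. Preprint, 2006.

\bibitem[DRS]{DRS} J.\ A.\ De Loera, J.\ Rambau and F.\ Santos,
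{\em Triangulations}. Springer, 2010.

\bibitem[DGX]{DGX} Y.-H.\ Du, B.\ Guo and S.-Y.\ Xie, Analytic and
algebraic Oka-1 approximation for smooth projective morphisms with
rationally connected fibers. arXiv:2609.11883.

\bibitem[DKZ]{DKZ} A.\ Dvorsky, S.\ Kaliman and M.\ Zaidenberg, Algebraic
ellipticity of quartic double spaces. arXiv:2610.07260.

\bibitem[F]{F} F.\ Forstneri\v c, Holomorphic flexibility properties of
complex manifolds. Amer.\ J.\ Math.\ 128 (2006), 239--270.

\bibitem[Go]{Go} A.\ Gournay, A Runge approximation theorem for
pseudo-holomorphic maps. Geom.\ Funct.\ Anal.\ 22 (2012), 311--351.

\bibitem[GR]{GR} R.\ C.\ Gunning and H.\ Rossi, {\em Analytic functions of
several complex variables}. Prentice-Hall, 1965.

\bibitem[KZ]{KZ} S.\ Kaliman and M.\ Zaidenberg, Gromov ellipticity and
subellipticity. Forum Math.\ 36 (2024), 373--376.

\bibitem[KMM]{KMM} J.\ Koll\'ar, Y.\ Miyaoka and S.\ Mori, Rationally
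connected varieties. J.\ Algebraic Geom.\ 1 (1992), 429--448.

\bibitem[KM]{KM} Y.\ Kusakabe and T.\ Miyazaki, Meromorphic approximation
of holomorphic maps into algebraically elliptic projective varieties.
arXiv:2610.32384.

\bibitem[La]{La} S.\ Lang, On quasi algebraic closure. Ann.\ of Math.\ 55
(1952), 373--390.

\bibitem[LT]{LT} F.\ L\'arusson and T.\ T.\ Truong, Approximation and
interpolation of regular maps from affine varieties to algebraic manifolds.
Math.\ Scand.\ 125 (2019), 199--209.

\bibitem[Mi]{Mi} E.\ Michael, Continuous selections II. Ann.\ of Math.\ 64
(1956), 562--580.

\bibitem[Ms]{Ms} H.\ Mishra, Morphism spaces on low degree hypersurfaces.
arXiv:2609.20783.

\bibitem[Ne]{Ne} G.\ Nenashev, A note on Fr\"oberg's conjecture for forms
of equal degrees. C.\ R.\ Math.\ Acad.\ Sci.\ Paris 355 (2017), 272--276.

\bibitem[St]{St} B.\ Sturmfels, Viro's theorem for complete intersections.
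Ann.\ Scuola Norm.\ Sup.\ Pisa Cl.\ Sci.\ 21 (1994), 377--386.

\end{thebibliography}
\end{document}
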